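\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cb}{C_b^\infty(M)}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\title{Ergodicity of smooth extensions of nilflows and unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
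\maketitle

\begin{abstract}
We determine which smooth real cocycles are ergodic over two classes of homogeneous parabolic flows. For almost every nilflow on an arbitrary compact nilmanifold, every smooth function of zero mean either is a smooth coboundary or defines an ergodic $\R$-extension. The same alternative holds, with square-integrable transfer functions, for unipotent flows on finite volume quotients of linear simple Lie groups of higher rank whose generator $X$ satisfies $\ad_X^5\neq0$. An example is the regular unipotent flow on $\SL_n(\Z)\backslash\SL_n(\R)$ for $n\geq4$. In both settings, the extension is ergodic exactly when the asymptotic variance of the function is positive.
\end{abstract}

\section{Introduction}

We study the ergodicity of real extensions of homogeneous parabolic flows. Much is known about these flows themselves, but very little about their infinite measure preserving extensions.

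Let $G$ be a connected Lie group with Lie algebra $\g$, let $\Gamma<G$ be a lattice, and let $\mu$ be the invariant probability measure on $M:=\Gamma\backslash G$. Each $X\in\g$ generates a flow $\phi_t(x)=x\exp(tX)$ on $M$. The \emph{extension} of $\phi$ by a function $f:M\to\R$ is the flow on $M\times\R$ given by
\[
\phi^f_t(x,r)=\big(\phi_t(x),\,r+S_tf(x)\big),\qquad\text{where}\qquad S_tf(x):=\int_0^tf(\phi_s(x))\,ds.
\]
It preserves $\mu\times\mathrm{Leb}$, and ergodicity will always refer to this measure. If $\phi$ is ergodic and $f$ is integrable, the extension is recurrent precisely when $f$ has zero mean \cite{At}. We call $f$ a \emph{coboundary}, with \emph{transfer function} $u$, if $S_tf=u\circ\phi_t-u$ almost everywhere for each $t$. For smooth $u$ this means that $f=Xu$. The extension by a coboundary is not ergodic, since $r-u(x)$ is invariant. The basic question is whether a smooth function of zero mean can fail to give an ergodic extension for any other reason.

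This question has been studied mostly over rotations, interval exchanges and surface flows (see \cite{Aa,Sch} for the general theory). The usual method looks for times at which the ergodic integrals are tight and the base is close to the identity on a set of definite measure \cite{LPV}. In this way, Fr\k{a}czek and Ulcigrai \cite{FU1,FU2} obtained a dichotomy between ergodic and reducible extensions of locally Hamiltonian flows, for functions in a subspace of finite codimension. For the flows considered here, ergodic integrals typically grow like a power of the time, and a different method is needed. Our answer is expressed through the \emph{asymptotic variance}
\begin{equation}\label{eq:variance}
\sigma^2(f):=\lim_{T\to\infty}\frac1T\,\|S_Tf\|_2^2 .
\end{equation}

\subsection{Ergodicity of extensions of nilflows}

When $G$ is nilpotent and simply connected, $M$ is a compact \emph{nilmanifold} and $\phi$ is a \emph{nilflow}.

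\begin{theorem}[Dichotomy for nilflows]\label{thm:nil}
Let $M$ be a compact nilmanifold. There is a set $\mathcal X\subseteq\g$ of full Lebesgue measure such that, for every $X\in\mathcal X$ and every smooth $f:M\to\R$ of zero mean, the limit \eqref{eq:variance} exists and:
\begin{enumerate}
\item if $\sigma(f)=0$, then $f=Xu$ for some $u\in C^\infty(M)$;
\item if $\sigma(f)>0$, then $\phi^f$ is ergodic.
\end{enumerate}
\end{theorem}

The set $\mathcal X$ does not depend on $f$. On a torus only the first case occurs. On any other nilmanifold, the second case holds for an open and dense set of functions of zero mean (Remark~\ref{rk:generic}). There is also a version in discrete time.

\begin{corollary}[Dichotomy for nilrotations]\label{cor:rot}
Let $M=\Gamma\backslash G$ be a compact nilmanifold. For almost every $a\in G$ and every smooth $f:M\to\R$ of zero mean, either $f(x)=u(xa)-u(x)$ for some $u\in C^\infty(M)$, or the map $(x,r)\mapsto(xa,r+f(x))$ is ergodic on $M\times\R$.
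\end{corollary}

The closest earlier results concern a single complex-valued cocycle over the skew-shift of the $2$-torus, the one that generates quadratic Weyl sums. Following work of Forrest \cite{Fo}, its ergodicity was proved for residual sets of frequencies by Fayad \cite{Fa} and by Greschonig, Nerurkar and Voln\'y \cite{GNV}. We know of no earlier ergodicity result for smooth extensions of typical nilflows, even on the Heisenberg manifold.

Smooth coboundaries over Diophantine nilflows were characterized by Flaminio and Forni \cite{FF}. The first case of Theorem~\ref{thm:nil} is a form of their result, and the new part is the second case. A related dichotomy for time-changes of nilflows, between measurable triviality and mixing, is due to Avila, Forni, Ravotti and Ulcigrai \cite{AFRU}, after \cite{AFU}. It holds for all ergodic nilflows, within a dense class of functions modelled on trigonometric polynomials. Here we discard a null set of nilflows, but allow every smooth function.

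\subsection{Ergodicity of extensions of unipotent flows}

We write $\Cb$ for the space of smooth functions which are bounded together with all their iterated derivatives along elements of $\g$. It contains the smooth functions of compact support.

\begin{theorem}[Dichotomy for unipotent flows]\label{thm:uni}
Let $G$ be a connected linear simple Lie group of real rank at least two, and let $\Gamma<G$ be any lattice. Let $X\in\g$ be such that $\ad_X$ is nilpotent and $\ad_X^5\neq0$. Then, for every real $f\in\Cb$ of zero mean, the limit \eqref{eq:variance} exists and:
\begin{enumerate}
\item if $\sigma(f)=0$, then $f$ is a coboundary with a transfer function in $L^2(M)$;
\item if $\sigma(f)>0$, then $\phi^f$ is ergodic.
\end{enumerate}
\end{theorem}

For $G=\SL_n(\R)$, the hypothesis says that $X$ is a nilpotent matrix with $X^3\neq0$. It also holds for the regular nilpotent elements of every split simple Lie algebra of rank at least two other than $\mathfrak{sl}_3(\R)$. Again, the second case is open and dense. We make no claim in rank one, or when $\ad_X^5=0$.

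The ergodic smooth extensions of unipotent flows that we know from the literature come from covering spaces, as in the work of Babillot and Ledrappier \cite{BL} on horocycle flows of abelian covers. They are defined by closed $1$-forms, and so have no counterpart in higher rank, where $H^1(\Gamma,\R)=0$. For the cohomological equation in higher rank, see Wang \cite{Wa}.

\subsection{Outline of the proof}

Both theorems follow from one criterion. It uses the following structure, which also underlies the arguments in \cite{FF,AFRU}.

\begin{definition}[Heisenberg triples]
Elements $X,Y,Z\in\g$ form a \emph{Heisenberg triple} if $[X,Y]=Z$ and $[X,Z]=[Y,Z]=0$.
\end{definition}

\begin{proposition}[Ergodicity from polynomial deviations]\label{prop:criterion}
Let $(X,Y,Z)$ be a Heisenberg triple such that the flow $\phi$ generated by $X$ is ergodic, and let $f\in\Cb$ be real. Suppose that, for some $0<\delta<1$, $C_0\geq1$ and some integer $k\geq1$, the following hold:
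\begin{enumerate}
\item[\textup{(U)}] \emph{Upper bound:} $\|S_Tf\|_1\leq C_0T^{1-\delta}$ for all $T\geq1$.
\item[\textup{(L)}] \emph{Lower bound:} $\displaystyle\limsup_{n\to\infty,\ n\in\N}\mu\big\{|S_n(Z^kf)|\geq n^\delta\big\}>0$.
\end{enumerate}
Then $\phi^f$ is ergodic.
\end{proposition}

As in Ratner's work on horocycle flows \cite{Ra}, we compare nearby orbits whose endpoints lie in a Lusin set. This approach was applied to skew-products without tightness by Chaika and Robertson \cite{CR}, who treated step functions over interval exchanges and combined it with a quantitative form of recurrence (see also \cite{ABT}). There, the displacement between two orbits comes from a jump of the cocycle. For a smooth cocycle it has to come from the derivatives of the ergodic integrals. The difficulty is that we need these derivatives at the times when $S_mf$ is bounded. Such times are rare, and (L) says nothing about them directly.

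We argue by contradiction, in two steps. If $\phi^f$ is not ergodic, we first show that, whenever $S_mf(x)$ is bounded and both endpoints are typical, the suitably scaled derivatives of $S_mf$ along $Y$ and $Z$ are $O(m^\eps)$. The reason is that, on a box of size a small negative power of $m$, the function $S_mf$ is close to a polynomial of bounded degree, and a polynomial cannot become large without taking moderate values on a definite proportion of a smaller box. We then compare two returns of the same length $m$, one from $x$ and one from $\phi_n(x)$. Since the flow shears $Y$ towards $Z$, the difference of the two derivatives recovers $S_n(Z^kf)$. As $m$ can be taken polynomial in $n$, this contradicts (L). The proof is given in \S~\ref{sec:returns}.

To verify (L) we bound fourth moments of ergodic integrals (\S~\ref{sec:moments}). For nilflows, perturbing $X$ in the direction $Y$ turns an ergodic integral into a quadratic exponential sum. For unipotent flows we use a Jordan chain of $\ad_X$ of length four, and no perturbation is needed.

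\section{Preliminaries and reductions}

We first fix notation and collect estimates on correlations. We then reduce the hypotheses of Proposition~\ref{prop:criterion} to moment bounds (\S~\ref{sec:firstmoment}) and prepare the induction on the step of a nilmanifold (\S~\ref{sec:quotient}).

\subsection{Basic definitions}

\subsubsection{Notation}

Write $e(t):=e^{2\pi it}$. Functions are complex-valued unless we say otherwise, and $\|\cdot\|_p$ is the norm of $L^p(M,\mu)$. An element $W\in\g$ acts by $Wh(x)=\frac{d}{ds}h(x\exp(sW))|_{s=0}$, and $\int Wh\,d\mu=0$ for $h\in\Cb$. We fix an inner product on $\g$. It defines the norms $\|\cdot\|_{C^r}$ and a distance on $M$ with $\dist(x,x\exp W)\leq|W|$. The constant $C$ may change from line to line.

Given a Heisenberg triple, we set
\[
U_th(x):=h(x\exp(tX)),\qquad V_sh(x):=h(x\exp(sY)),\qquad R_\theta h(x):=h(x\exp(\theta Z)).
\]
The Baker--Campbell--Hausdorff formula gives
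\begin{align}
\exp(sY)\exp(tX)&=\exp(tX)\exp(sY)\exp(-stZ),\label{eq:comm}\\
\exp\big(t(X+\tau Y)\big)&=\exp(t\tau Y)\exp(tX)\exp\big(\tfrac12\tau t^2Z\big).\label{eq:bch}
\end{align}

\subsubsection{The variance form}

For $h,w\in L^2(M)$ we have
\begin{equation}\label{eq:fejer}
\langle S_Th,S_Tw\rangle=\int_\R\big(T-\min(T,|t|)\big)\langle U_th,w\rangle\,dt.
\end{equation}
Thus, on any linear space of functions whose correlations are integrable in $t$,
\[
\B(h,w):=\int_\R\langle U_th,w\rangle\,dt=\lim_{T\to\infty}\frac1T\langle S_Th,S_Tw\rangle
\]
is a non-negative Hermitian form with $\B(h,h)=\sigma^2(h)$, and
\begin{equation}\label{eq:CS}
|\B(h,w)|\leq\sigma(h)\sigma(w),\qquad\|S_Th\|_2^2\leq T\int_\R|\langle U_th,h\rangle|\,dt.
\end{equation}

\subsubsection{Central characters of nilmanifolds}\label{sec:nildefs}

Let $G$ be simply connected and nilpotent of step $\ell\geq2$. Let $\g^{(1)}=\g$ and $\g^{(j+1)}=[\g,\g^{(j)}]$, and put $G^{(j)}=\exp\g^{(j)}$ and $\z:=\g^{(\ell)}$. Each $\Gamma\cap G^{(j)}$ is a lattice in $G^{(j)}$, and its logarithm spans $\g^{(j)}$ (see \cite[Chapter~5]{CG}). The central torus $G^{(\ell)}/(\Gamma\cap G^{(\ell)})$ acts freely on $M$, and the quotient $M'$ is a nilmanifold of step $\ell-1$.

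Let $\Lambda\subseteq\z^*$ be the lattice dual to $\log(\Gamma\cap G^{(\ell)})$. Then $L^2(M)$ is the orthogonal sum of the $G$-invariant spaces
\[
H_\chi:=\{h:\ h(x\exp W)=e(\chi(W))h(x)\text{ for all }W\in\z\},\qquad\chi\in\Lambda,
\]
and $H_0=L^2(M')$. The projection $h\mapsto h_\chi$ onto $H_\chi$ is an average over the central torus against a character. It therefore commutes with $G$ and does not increase the $L^1$ and $C^r$ norms. Integration by parts on the torus gives
\begin{equation}\label{eq:rapid}
\|h_\chi\|_{C^r}\leq C_{r,j}\,|\chi|^{-j}\|h\|_{C^{r+j}}\qquad(\chi\neq0,\ j\geq0).
\end{equation}

Fix finitely many $Y_i\in\log(\Gamma\cap G^{(\ell-1)})$ which span $\g^{(\ell-1)}$. Since $[\g,\g^{(\ell-1)}]=\z$, the expression $\max_i\|\chi([\,\cdot\,,Y_i])\|$ is a norm on $\z^*$. For each $\chi\in\Lambda\setminus\{0\}$ we can thus choose $Y_\chi$ among the $Y_i$ so that the linear forms
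\[
c_\chi(X):=\chi([X,Y_\chi])
\]
have norms bounded away from zero. By the Borel--Cantelli lemma, almost every $X\in\g$ satisfies
\begin{equation}\label{eq:dioph}
\inf_{\chi\in\Lambda\setminus\{0\}}|\chi|^{\dim\z+1}|c_\chi(X)|>0.
\end{equation}

Whenever a character $\chi\neq0$ is fixed, we use the Heisenberg triple with $Y=Y_\chi$ and $Z=[X,Y]$, and we write $c=c_\chi(X)$. By \eqref{eq:comm}, on smooth functions in $H_\chi$,
\begin{equation}\label{eq:weyl}
V_sU_t=e(-cst)\,U_tV_s,\qquad YU_t=U_tY-2\pi ict\,U_t.
\end{equation}
It follows that $2\pi ict\langle U_th,w\rangle=\langle U_tYh,w\rangle+\langle U_th,Yw\rangle$ for smooth $h,w\in H_\chi$. Using this twice, we obtain
\begin{equation}\label{eq:nilcorr}
|\langle U_th,w\rangle|\leq C(1+|ct|)^{-2}\|h\|_{C^2}\|w\|_{C^2},
\end{equation}
with $C$ independent of $\chi$.

\subsubsection{Jordan chains and decay of correlations}\label{sec:unidefs}

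Now let $G$ and $X$ be as in Theorem~\ref{thm:uni}, and let $\nu\geq5$ be the largest integer with $\ad_X^\nu\neq0$. By the Jacobson--Morozov theorem there is $H\in\g$ such that $\g=\bigoplus_{|j|\leq\nu}\g_j$, where $\g_j$ is the eigenspace of $\ad_H$ for the integer $j$, the element $X$ lies in $\g_2$, and $\ad_X^\nu:\g_{-\nu}\to\g_\nu$ is an isomorphism of non-zero spaces. Choose $0\neq W_*\in\g_{-\nu}$ and set
\[
W_j:=(-\ad_X)^{\nu-j}W_*\in\g_{\nu-2j}\quad(0\leq j\leq3),\qquad Z:=W_0\neq0,\qquad Y:=-W_1.
\]
Then $[X,Y]=Z$, while $[X,Z]\in\g_{\nu+2}=0$ and $[Y,Z]\in\g_{2\nu-2}=0$. So $(X,Y,Z)$ is a Heisenberg triple. The grading also shows that $\ad_Z^3=0$.

We use the following bound of Oh. There is $r$ such that, for every $\eps>0$, all $h,w\in\Cb$ of zero mean and all $a\in G$,
\begin{equation}\label{eq:oh}
\Big|\int_Mh(xa)\overline{w(x)}\,d\mu(x)\Big|\leq C_\eps\|\Ad a\|^{-\frac12+\eps}\|h\|_{C^r}\|w\|_{C^r}.
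\end{equation}
This is \cite[Theorem~1.1]{Oh} for the strongly orthogonal system consisting of the highest root alone. It is stated there for vectors that are finite under a maximal compact subgroup, and it passes to smooth vectors by the standard summation over isotypic components \cite[\S~3]{KS}.

\begin{lemma}[Correlations of unipotent flows]\label{lem:unicorr}
For $h,w\in\Cb$ of zero mean and $t\in\R$,
\[
|\langle U_th,w\rangle|\leq C(1+|t|)^{-9/4}\|h\|_{C^r}\|w\|_{C^r}.
\]
Moreover, if $\sigma(h)>0$, then $\sigma(Zh)>0$.
\end{lemma}

\begin{proof}
The grading of $\g$ induces one on $\mathrm{End}(\g)$. The component of degree $10$ of $\Ad\exp(tX)$ is $t^5\ad_X^5/5!$, so $\|\Ad\exp(tX)\|\geq C^{-1}|t|^5$. The first claim follows from \eqref{eq:oh} with $\eps=1/20$.

The component of degree $6$ of $\Ad\exp(tX+\theta Z)$ is $t^3\ad_X^3/6$ if $\nu\neq6$, and $t^3\ad_X^3/6+\theta\ad_Z$ if $\nu=6$. The non-zero operators $\ad_X^3$ and $\ad_Z$ are linearly independent, because only the first vanishes on $H$. Hence $\|\Ad\exp(tX+\theta Z)\|\geq C^{-1}|t|^3$ for all $\theta$, and \eqref{eq:oh} bounds $|\langle U_tR_\theta h,h\rangle|$ by a multiple of $(1+|t|)^{-5/4}$, uniformly in $\theta$. For fixed $t$ this correlation tends to zero as $\theta\to\infty$, again by \eqref{eq:oh}. By dominated convergence, $\B(R_\theta h,h)\to0$.

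Suppose that $\sigma(Zh)=0$. Since $R_\theta$ commutes with the flow, $\|S_T(R_\theta h-h)\|_2\leq|\theta|\,\|S_T(Zh)\|_2$, so $\sigma(R_\theta h-h)=0$. By \eqref{eq:CS}, $\sigma^2(h)=\B(R_\theta h,h)$ for every $\theta$, and therefore $\sigma(h)=0$.
\end{proof}

\subsection{From deviations to moments}\label{sec:firstmoment}

We will apply the criterion in the following form.

\begin{lemma}[Moment form of the criterion]\label{lem:moment}
Let $f\in\Cb$ and $g=Z^kf$. Suppose that $\|S_Tf\|_2+\|S_Tg\|_2\leq C\sqrt T$ for $T\geq1$, and that $\limsup_{n\in\N}\|S_ng\|_1/\sqrt n>0$. Then \textup{(U)} and \textup{(L)} hold with $\delta=1/4$.
\end{lemma}

\begin{proof}
Condition (U) is immediate. Condition (L) follows from the Paley--Zygmund inequality $\mu\{|h|\geq\frac12\|h\|_1\}\geq\frac14\|h\|_1^2/\|h\|_2^2$, applied to $h=S_ng$.
\end{proof}

The lower bound on the first moment will come from H\"older's inequality
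\begin{equation}\label{eq:holder}
\|h\|_1\geq\|h\|_2^3\,/\,\|h\|_4^2.
\end{equation}

\subsection{From a nilmanifold to its quotient}\label{sec:quotient}

We return to the setting of \S~\ref{sec:nildefs}. The two lemmas below allow us to pass to $M'$ when the non-trivial central characters contribute nothing to the variance. The first is essentially contained in \cite{FF}. We include a short proof of the form we need.

\begin{lemma}[Components of zero variance]\label{lem:cohom}
Let $\chi\neq0$ and $c=c_\chi(X)\neq0$. If $h\in H_\chi$ is smooth and $\sigma(h)=0$, then $h=Xv$ for a smooth $v\in H_\chi$. For every $r$ there are $r'$ and $C_r$, independent of $\chi$ and $h$, such that
\[
\|v\|_{C^r}\leq C_r(1+|c|^{-1})^{r'}\|h\|_{C^{r'}}.
\]
\end{lemma}

\begin{proof}
Fix $\beta\in C_c^\infty(\R)$ with $\beta(0)=1$, and set
\[
h^t:=\int_\R\beta(\xi)\,e(-\xi t)\,V_{\xi/c}h\,d\xi,\qquad A:=\int_\R\beta(\xi)\,V_{\xi/c}\,d\xi.
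\]
By Fourier inversion, $\int_\R h^t\,dt=h$. By \eqref{eq:weyl}, $U_th^t=AU_th$.

Since $G$ is nilpotent, right translation by $\exp W$ has norm at most $C_r(1+|W|)^{\ell r}$ on $C^r(M)$. Integrating by parts $j$ times in $\xi$, we get
\[
\|h^t\|_{C^r}\leq C_{r,j}(1+|t|)^{-j}(1+|c|^{-1})^{j+\ell r}\|h\|_{C^{r+j}}.
\]
We also have $\|S_th^t\|_{C^r}\leq C_r(1+|t|)^{\ell r+1}\|h^t\|_{C^r}$. Taking $j=\ell r+3$ shows that $v:=-\int_\R S_th^t\,dt$ converges in every $C^r(M)$ and satisfies the stated bounds. Moreover,
\[
h-Xv=h+\int_\R(U_th^t-h^t)\,dt=\int_\R AU_th\,dt.
\]
The inner product of the right-hand side with a smooth $w\in H_\chi$ is $\B(h,A^*w)$, which vanishes by \eqref{eq:CS}. Hence $h=Xv$.
\end{proof}

The second lemma adapts the wrapping of curves around the central fibres that is used in \cite{AFRU} to lift mixing.

\begin{lemma}[Lifting ergodicity]\label{lem:lift}
Suppose that $c_\chi(X)\neq0$ for all $\chi\neq0$. Let $f:M'\to\R$ be smooth. If the extension by $f$ is ergodic on $M'\times\R$, then it is ergodic on $M\times\R$.
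\end{lemma}

\begin{proof}
Let $F$ be a bounded invariant function on $M\times\R$. The central torus commutes with $\phi^f$, so each component $F_\chi$ is invariant. By hypothesis $F_0$ is constant. Suppose that $F_\chi\neq0$ for some $\chi\neq0$.

For every $a\in\R$, the function $F_\chi(x,r+a)\overline{F_\chi(x,r)}$ is invariant and is defined on $M'\times\R$, so it equals a constant $\zeta(a)$. In particular we may normalize so that $|F_\chi|=1$. Then $\zeta$ is a measurable character of $\R$, and so $F_\chi(x,r)=e(\xi r)u(x)$ for some $\xi\in\R$ and some $u\in H_\chi$ of modulus one. The invariance of $F_\chi$ says that $u$ is fixed by the unitary operators $\widetilde U_t:=e(\xi S_tf)U_t$ of $H_\chi$.

Since $Zf=0$, we have $Y(S_tf)=S_t(Yf)$. So, for smooth $w\in H_\chi$, \eqref{eq:weyl} gives
\[
Y\widetilde U_tw=2\pi i\big(\xi S_t(Yf)-ct\big)\widetilde U_tw+\widetilde U_tYw.
\]
Taking the inner product with $w$, we find
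\[
2\pi|ct|\,|\langle\widetilde U_tw,w\rangle|\leq2\pi|\xi|\,\|S_t(Yf)\|_1\|w\|_\infty^2+2\|w\|_2\|Yw\|_2.
\]
The function $Yf$ has zero mean and the flow on $M'$ is ergodic, so the right-hand side is $o(t)$. Thus $\langle\widetilde U_tw,w\rangle\to0$ for smooth $w\in H_\chi$, and by density for all $w\in H_\chi$. This fails for $w=u$, a contradiction.
\end{proof}

\section{Good returns and the ergodicity criterion}\label{sec:returns}

In this section we prove Proposition~\ref{prop:criterion}. We work under its hypotheses and assume, for contradiction, that \emph{$\phi^f$ is not ergodic}. Set $g:=Z^kf$, let $p>0$ be the upper limit in (L), and let $\eta:=p/8$.

\subsection{Construction of the good set}

We first show that an invariant function rules out displacements of moderate size between nearby orbits.

\begin{lemma}[Forbidden displacements]\label{lem:gap}
There are a compact set $K_0\subseteq M$ with $\mu(K_0)>1-\eta$ and numbers $b,\rho_0>0$ with the following property. Let $m\in\N$, and suppose that $x$, $x'$, $\phi_m(x)$ and $\phi_m(x')$ lie in $K_0$ and satisfy
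\[
\dist(x,x')\leq\rho_0,\qquad\dist(\phi_m(x),\phi_m(x'))\leq\rho_0,\qquad|S_mf(x)|\leq2.
\]
Then $|S_mf(x')-S_mf(x)|\notin[b/4,2b]$.
\end{lemma}

\begin{proof}
Take a non-constant bounded invariant function on $M\times\R$ and convolve it in the second variable with a narrow smooth bump. We obtain a non-constant invariant function $F$ such that $x\mapsto F_x:=F(x,\cdot)$ is a measurable map into $C(\R)$, with the topology of locally uniform convergence. For each $t$ and almost every $x$,
\begin{equation}\label{eq:inv}
F_{\phi_t(x)}\big(r+S_tf(x)\big)=F_x(r)\qquad\text{for all }r\in\R.
\end{equation}
The set of $x$ for which $F_x$ is constant is $\phi$-invariant. It cannot have full measure, since $F$ would then be a non-constant invariant function on $M$. By ergodicity it is null, so the periods of $F_x$ form a discrete group for almost every $x$.

Choose $b>0$ so that, for $x$ in a set of measure greater than $1-\eta$, the function $F_x$ has no period in $(0,2b]$. By Lusin's theorem, this set contains a compact set $K_0$ of measure greater than $1-\eta$ on which $x\mapsto F_x$ is continuous and \eqref{eq:inv} holds for all $t\in\N$.

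Suppose that the conclusion fails for a sequence of values of $\rho_0$ tending to zero. Along a subsequence of the counterexamples, $x$ and $x'$ converge to a point $x_\infty\in K_0$, their images converge to a point $y_\infty\in K_0$, the numbers $S_mf(x)$ converge to some $a$, and the differences $S_mf(x')-S_mf(x)$ converge to some $v$ with $|v|\in[b/4,2b]$. Passing to the limit in \eqref{eq:inv} gives
\[
F_{y_\infty}(r+a)=F_{x_\infty}(r)=F_{y_\infty}(r+a+v)\qquad\text{for all }r.
\]
So $|v|$ is a period of $F_{y_\infty}$, contrary to the choice of $K_0$.
\end{proof}

Next we restrict to uniform density points of $K_0$ for the $\R^2$-action generated by $Y$ and $Z$.

\begin{lemma}[Uniform density]\label{lem:density}
There are a set $K\subseteq K_0$ with $\mu(K)>1-\eta$ and a non-decreasing function $\vartheta$, with $\vartheta(\rho)\to0$ as $\rho\to0$, such that for all $x\in K$ and $0<\alpha,\beta\leq\rho$,
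\[
\mathrm{Leb}\big\{(s,\theta):\ |s|\leq\alpha,\ |\theta|\leq\beta,\ x\exp(sY+\theta Z)\notin K_0\big\}\leq4\alpha\beta\,\vartheta(\rho).
\]
\end{lemma}

\begin{proof}
The strong density theorem \cite[Chapter~IV]{Sa} states that almost every point of a measurable subset of $\R^2$ is a density point with respect to rectangles with sides parallel to the axes. Apply it, for each $x$, to $\{(s,\theta):x\exp(sY+\theta Z)\in K_0\}$. By Fubini's theorem and the invariance of $\mu$, for almost every $x\in K_0$ the measure in the statement is $o(\alpha\beta)$ as $\alpha,\beta\to0$. Egorov's theorem provides $K$ and $\vartheta$.
\end{proof}

\begin{definition}[Good returns]
A pair $(x,m)\in M\times\N$, with $m\geq1$, is a \emph{good return} if $x\in K$, $\phi_m(x)\in K$ and $|S_mf(x)|\leq2$.
\end{definition}

\subsection{Derivative estimates at good returns}

Define the weighted integrals
\[
J_m(x):=\int_0^mt\,g(\phi_t(x))\,dt.
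\]

\begin{proposition}[Small derivatives at good returns]\label{prop:flat}
For every $\eps>0$ there is $C>0$ such that every good return $(x,m)$ satisfies
\[
|S_mg(x)|\leq Cm^\eps,\qquad|J_m(x)|\leq Cm^{1+\eps}.
\]
\end{proposition}

\begin{proof}
Since $g$ is bounded, it is enough to consider large $m$. All constants and thresholds below are independent of $x$. Fix an integer $d\geq\max(k,k/\eps)$, and write $\rho_m:=m^{-1/d}$ and $Q(\rho):=[-\rho,\rho]^2$.

\smallskip
\noindent\emph{Polynomial approximation.} For $(u,\theta)\in\R^2$, set
\[
x_{u,\theta}:=x\exp\big(\tfrac umY+\theta Z\big),\qquad\Delta(u,\theta):=S_mf(x_{u,\theta})-S_mf(x).
\]
By \eqref{eq:comm},
\begin{equation}\label{eq:shear}
\phi_t(x_{u,\theta})=\phi_t(x)\exp\Big(\tfrac umY+\big(\theta-\tfrac{ut}{m}\big)Z\Big).
\end{equation}
Hence, for $i+j\geq1$,
\begin{equation}\label{eq:derivs}
\partial_u^i\partial_\theta^j\Delta(u,\theta)=\int_0^m\Big[\Big(\frac{Y-tZ}{m}\Big)^iZ^jf\Big]\big(\phi_t(x_{u,\theta})\big)\,dt,
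\end{equation}
which is at most $C_{i,j}\,m$ in absolute value. Let $P$ be the Taylor polynomial of $\Delta$ of degree $d$ at the origin. Then $P(0,0)=0$, and
\begin{equation}\label{eq:taylor}
|\Delta-P|\leq Cm\rho_m^{d+1}=C\rho_m\qquad\text{on }Q(\rho_m).
\end{equation}
By scaling and the equivalence of norms on polynomials of degree at most $d$,
\begin{equation}\label{eq:markov}
\max_{Q(\rho)}|\partial_u^i\partial_\theta^jP|\leq C_d\,\rho^{-i-j}\max_{Q(\rho)}|P|\qquad\text{for all }\rho>0.
\end{equation}
The case $i+j=1$ shows that $|P|\geq\frac12\max_{Q(\rho)}|P|$ on a proportion at least $\kappa$ of $Q(\rho)$, where $\kappa>0$ depends only on $d$.

\smallskip
\noindent\emph{The polynomial is bounded.} We claim that $\max_{Q(\rho_m)}|P|\leq b$ for large $m$. If not, since $P(0,0)=0$, there is $0<\rho\leq\rho_m$ with $\max_{Q(\rho)}|P|=b$. By \eqref{eq:taylor}, for large $m$ we have $|\Delta|\in[b/4,2b]$ on a proportion at least $\kappa$ of $Q(\rho)$.

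By Lemma~\ref{lem:density}, the proportion of $(u,\theta)\in Q(\rho)$ with $x_{u,\theta}\notin K_0$ is at most $\vartheta(\rho_m)$. The map $(u,\theta)\mapsto(u,\theta-u)$ preserves area and sends $Q(\rho)$ into $[-\rho,\rho]\times[-2\rho,2\rho]$. So, by \eqref{eq:shear} with $t=m$ and the same lemma at $\phi_m(x)$, the proportion with $\phi_m(x_{u,\theta})\notin K_0$ is at most $2\vartheta(2\rho_m)$.

For large $m$ we have $3\vartheta(2\rho_m)<\kappa$. We can then find $(u,\theta)\in Q(\rho)$ such that $x':=x_{u,\theta}$ and $\phi_m(x')$ lie in $K_0$ and $|\Delta(u,\theta)|\in[b/4,2b]$. Both $\dist(x,x')$ and $\dist(\phi_m(x),\phi_m(x'))$ are at most $C\rho_m$, which is less than $\rho_0$ for large $m$. This contradicts Lemma~\ref{lem:gap} and proves the claim.

\smallskip
\noindent\emph{Conclusion.} By the claim and \eqref{eq:markov}, the derivatives of $\Delta$ of order $k$ at the origin are at most $Cm^{k/d}\leq Cm^\eps$ in absolute value. By \eqref{eq:derivs},
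\[
\partial_\theta^k\Delta(0,0)=S_mg(x),\qquad\partial_u\partial_\theta^{k-1}\Delta(0,0)=\frac1mS_m(YZ^{k-1}f)(x)-\frac1mJ_m(x).
\]
Since $YZ^{k-1}f$ is bounded, both estimates follow.
\end{proof}

\subsection{Returns in polynomial time}

Assumption (U) is used only through the following quantitative version of Atkinson's theorem.

\begin{lemma}[Polynomial recurrence]\label{lem:rec}
Let $E\subseteq M$ have measure $\beta>0$, and let $q\geq1$ be an integer. There are $x\in E$ and $m\in\N$ such that
\[
\phi_m(x)\in E,\qquad|S_mf(x)|\leq1,\qquad q\leq m\leq\big(12C_0\,q/\beta^2\big)^{1/\delta}.
\]
\end{lemma}

\begin{proof}
Let $E_j:=\phi^f_{jq}(E\times[0,1])$, and suppose that $E_1,\dots,E_L$ are pairwise disjoint. Put $R:=2C_0(Lq)^{1-\delta}/\beta\geq1$. By (U) and Markov's inequality, $\mu\{|S_{jq}f|>R\}\leq\beta/2$ for $1\leq j\leq L$. So each $E_j$ meets $M\times[-R,R+1]$ in measure at least $\beta/2$. Hence $L\beta/2\leq3R$, that is,
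\[
(Lq)^\delta\leq12C_0\,q/\beta^2.
\]
In particular there is a largest such $L$. For this $L$, the set $E_{L+1}$ meets some $E_j$ with $1\leq j\leq L$. Then $m:=(L+1-j)q$ lies between $q$ and $Lq$, and $\phi_m^f(E\times[0,1])$ meets $E\times[0,1]$.
\end{proof}

\subsection{Comparison of two good returns}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
By (L) and the choice of $\eta$, there are infinitely many $n\in\N$ for which the set
\[
\big\{x\in K:\ \phi_n(x)\in K,\ |S_ng(x)|\geq n^\delta\big\}
\]
has measure at least $p/4$. Fix such an $n$. Since $|S_nf|\leq n\|f\|_\infty$, this set has a subset $E$, with $\mu(E)\geq1/(Cn)$, on which $S_nf$ takes values in an interval of length one. Lemma~\ref{lem:rec} with $q=n^2$ gives $x\in E$ and $m$ such that
\[
y:=\phi_m(x)\in E,\qquad|S_mf(x)|\leq1,\qquad n^2\leq m\leq Cn^{4/\delta}.
\]
So $(x,m)$ is a good return. The pair $(\phi_n(x),m)$ is one as well, because $\phi_n(x)$ and $\phi_n(y)$ lie in $K$ and
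\[
|S_mf(\phi_n(x))|=|S_mf(x)+S_nf(y)-S_nf(x)|\leq2.
\]

Write $J_m(\phi_n(x))=\int_n^{m+n}(t-n)g(\phi_t(x))\,dt$ and split the integral as $\int_0^m-\int_0^n+\int_m^{m+n}$. This gives
\[
J_m(\phi_n(x))-J_m(x)=m\,S_ng(y)-n\,S_mg(x)+\int_0^n(t-n)\big(g(\phi_t(y))-g(\phi_t(x))\big)\,dt.
\]
The last integral is at most $n^2\|g\|_\infty\leq m\|g\|_\infty$ in absolute value. Apply Proposition~\ref{prop:flat}, with $\eps=\delta^2/8$, to both good returns, and divide by $m$. Since $y\in E$, we obtain
\[
n^\delta\leq|S_ng(y)|\leq Cm^\eps\leq Cn^{\delta/2},
\]
with $C$ independent of $n$. This is false for large $n$. Hence $\phi^f$ is ergodic.
\end{proof}

\section{Fourth moments of ergodic integrals}\label{sec:moments}

We now prove the fourth moment bounds, first for nilflows and then for unipotent flows, and deduce the main results in \S~\ref{sec:final}.

\subsection{Nilflows and quadratic exponential sums}

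We use the notation of \S~\ref{sec:nildefs}. When the generator varies, we write $S_T^X$ for the ergodic integrals.

\begin{proposition}[Fourth moments for typical nilflows]\label{prop:nil4}
For almost every $X\in\g$ and every $\chi\in\Lambda\setminus\{0\}$, there are integers $n_i\to\infty$ such that
\[
\sup_i\ \|S^X_{n_i}h\|_4/\sqrt{n_i}<\infty\qquad\text{for every smooth }h\in H_\chi.
\]
\end{proposition}

The proposition follows from an averaged estimate, which is a variant of Zygmund's $L^4$ inequality for frequencies on a parabola \cite{Zy}.

\begin{lemma}[Averaging over the generator]\label{lem:zyg}
Let $\chi\neq0$, $Y=Y_\chi$ and $c=c_\chi(X)\neq0$. There is $C$, depending on $c$, such that for all smooth $h\in H_\chi$ and $T\geq1$,
\[
\int_0^1\|S_T^{X+\tau Y}h\|_4^4\,d\tau\leq CT^2\|h\|_{C^6}^4.
\]
\end{lemma}

\begin{proof}
Assume that $\|h\|_{C^6}=1$ and fix $x=\Gamma a\in M$. The constants below do not depend on $x$.

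\smallskip
\noindent\emph{Fourier expansion along $Y$.} The element $\gamma:=\exp Y$ lies in $\Gamma\cap G^{(\ell-1)}$. Hence $x\gamma=xz$, where $z:=a^{-1}\gamma^{-1}a\gamma\in G^{(\ell)}$. Let $\lambda:=\chi(\log z)$. For every smooth $w\in H_\chi$, the function $s\mapsto e(-\lambda s)w(x\exp(sY))$ is then $1$-periodic. We can therefore write
\[
U_th(x\exp(sY))=\sum_{\omega\in\lambda+\Z}a_\omega(t)\,e(\omega s).
\]
By \eqref{eq:weyl},
\[
a_\omega(t)=\int_0^1h\big(\phi_t(x)\exp(sY)\big)\,e\big(-(\omega+ct)s\big)\,ds.
\]
The integrand is $1$-periodic, and remains so when $h$ is replaced by $Y^jh$. Integration by parts gives $|a_\omega(t)|\leq C(1+|\omega+ct|)^{-6}$.

\smallskip
\noindent\emph{The perturbed integral.} By \eqref{eq:bch},
\[
h\big(x\exp(sY)\exp(t(X+\tau Y))\big)=\sum_\omega a_\omega(t)\,e\big(\omega s+\tau\omega t+\tfrac12\tau ct^2\big).
\]
Completing the square and integrating in $t$, we get
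\[
\Sigma(s,\tau):=S_T^{X+\tau Y}h(x\exp(sY))=\sum_\omega b_\omega(\tau)\,e\Big(\omega s-\frac{\tau\omega^2}{2c}\Big),
\]
where
\[
b_\omega(\tau):=\int_0^Ta_\omega(t)\,e\Big(\frac{\tau(\omega+ct)^2}{2c}\Big)dt.
\]
The function $b_\omega$ and its first two derivatives are bounded by $D_\omega:=C\int_0^T(1+|\omega+ct|)^{-2}dt$. These numbers satisfy $\sup_\omega D_\omega\leq C$ and $\sum_\omega D_\omega\leq CT$.

\smallskip
\noindent\emph{The fourth moment.} Fix a non-negative $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. By orthogonality in $s$,
\[
\int_\R\psi(\tau)\int_0^1|\Sigma(s,\tau)|^4\,ds\,d\tau=\sum_\omega\sum_{i,j\in\Z}\int_\R\psi\,b_\omega\,b_{\omega+i+j}\,\overline{b_{\omega+i}}\ \overline{b_{\omega+j}}\ e\Big(-\frac{\tau ij}{c}\Big)d\tau.
\]
The terms with $ij=0$ contribute at most $C(\sum_\omega D_\omega^2)^2\leq CT^2$. If $ij\neq0$, two integrations by parts in $\tau$ bound the corresponding term by $C(ij)^{-2}D_\omega$, so these terms contribute at most $CT$. To conclude, integrate over $x$ and use that $\exp(sY)$ preserves $\mu$.
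\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nil4}]
As $\Lambda$ is countable, we may fix $\chi$. Let $(\varphi_j)_{j\geq1}$ be an orthonormal basis of Laplace eigenfunctions on $M$, ordered by eigenvalue. By Weyl's law and the Sobolev embedding, $\|\varphi_j\|_{C^6}\leq Cj^N$ for some $N$, and the coefficients of a smooth function in this basis decay faster than any power of $j$. Set $h_j:=j^{-N-2}(\varphi_j)_\chi$. Then $\sum_j\|h_j\|_{C^6}<\infty$, and every smooth $h\in H_\chi$ is a sum $\sum_j\alpha_jh_j$ with bounded coefficients. Consequently,
\[
\frac{\|S_n^Xh\|_4}{\sqrt n}\leq\sup_j|\alpha_j|\cdot\Phi_n(X),\qquad\text{where}\quad\Phi_n(X):=\frac1{\sqrt n}\sum_j\|S_n^Xh_j\|_4.
\]
If $c_\chi(X)\neq0$, Lemma~\ref{lem:zyg} shows that $\int_0^1\Phi_n(X+\tau Y_\chi)\,d\tau$ is bounded in $n$. By Fatou's lemma, $\liminf_n\Phi_n(X+\tau Y_\chi)<\infty$ for almost every $\tau\in[0,1]$. By Fubini's theorem, $\liminf_n\Phi_n(X)<\infty$ for almost every $X\in\g$.
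\end{proof}

\subsection{Unipotent flows and Jordan chains}

We now use the notation of \S~\ref{sec:unidefs}. As in proofs of multiple mixing \cite{Ma,BEG}, we exploit the invariance of a multiple correlation under the diagonal action in order to move one factor much more than the others.

\begin{proposition}[Fourth moments for unipotent flows]\label{prop:uni4}
Let $f\in\Cb$ be real and let $g:=Z^9f$. Then $\|S_Tg\|_4\leq C\sqrt T$ for all $T\geq1$.
\end{proposition}

\begin{proof}
For $t_1\leq t_2\leq t_3\leq t_4$, write
\[
I(h_1,h_2,h_3,h_4):=\int_M\prod_{i=1}^4U_{t_i}h_i\,d\mu,\qquad a:=\max(t_2-t_1,\,t_4-t_3).
\]
It is enough to show that
\begin{equation}\label{eq:fourpoint}
|I(g,g,g,g)|\leq C(1+a)^{-3}.
\end{equation}
Indeed, the right-hand side is integrable in the two gaps $t_2-t_1$ and $t_4-t_3$, and the remaining variables $t_1,t_3\in[0,T]$ contribute a factor $T^2$. In proving \eqref{eq:fourpoint} we may assume that $a\geq1$. We also assume that $a=t_2-t_1$, since the other case is the same with the order of the four times reversed.

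\smallskip
\noindent\emph{An identity for correlations.} For a real polynomial $P$ of degree at most three, set $W_P(t):=\sum_{j=0}^3P^{(j)}(t)W_j\in\g$. Since $-\ad_XW_j=W_{j-1}$ for $j\geq1$ and $\ad_XW_0=0$, we have $W_P'=-\ad_XW_P$. Thus $W_P(t)=\Ad(\exp(-tX))W_P(0)$, which means that $W_P(0)U_th=U_t(W_P(t)h)$. The derivative of $\prod_iU_{t_i}h_i$ along $W_P(0)$ has zero integral, so
\begin{equation}\label{eq:leibniz}
\sum_{i=1}^4I\big(h_1,\dots,W_P(t_i)h_i,\dots,h_4\big)=0.
\end{equation}

\smallskip
\noindent\emph{Choice of the polynomial.} Take
\[
P(t):=\prod_{i=2}^4\frac{t_i-t}{t_i-t_1},
\]
so that $P(t_1)=1$ and $P(t_i)=0$ for $i\geq2$. Let $D:=t_4-t_1\geq1$. Since $t_4-t_3\leq a\leq t_3-t_1$, we have $t_3-t_1\geq D/2$, and the product of the denominators is at least $aD^2/2$. Hence $|P^{(j)}|\leq12/a$ on $[t_1,t_4]$ for $j=1,2,3$.

With this choice, \eqref{eq:leibniz} expresses $I(Zh_1,h_2,h_3,h_4)$ as a combination of twelve terms, with coefficients at most $12/a$ in absolute value. Each term is obtained from $I(h_1,h_2,h_3,h_4)$ by applying one of $W_1,W_2,W_3$ to one of the four functions.

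\smallskip
\noindent\emph{Iteration.} Let $\mathcal D_l:=Z^l\Cb$. Since $\ad_Z^3=0$, for $W\in\g$ and $l\geq2$ we have
\[
WZ^l=\sum_{i=0}^2\binom liZ^{l-i}\big((-\ad_Z)^iW\big),\qquad\text{and so}\qquad W\mathcal D_l\subseteq\mathcal D_{l-2}.
\]
The previous step therefore replaces a correlation whose first function lies in $\mathcal D_l$, with $l\geq3$, by correlations whose first function lies in $\mathcal D_{l-3}$, and it gains a factor $C/a$. Starting from $g\in\mathcal D_9$, we can do this three times. The functions that appear belong to a finite subset of $\Cb$ which does not depend on the times. The final correlations are thus bounded, and \eqref{eq:fourpoint} follows.
\end{proof}

\subsection{Final arguments}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
We argue by induction on the step $\ell$. We prove at the same time that, for $X\in\mathcal X$, the flow is ergodic and there are $C$ and $r$ such that
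\begin{equation}\label{eq:L2}
\|S_Tf\|_2\leq C\sqrt T\,\|f\|_{C^r}\qquad\text{for all }T\geq1\text{ and all smooth }f\text{ of zero mean}.
\end{equation}
If $\ell=1$, then $M$ is a torus and we let $\mathcal X$ be the set of Diophantine vectors. By Fourier series, every smooth $f$ of zero mean is a smooth coboundary, and all the claims follow.

Let $\ell\geq2$. Define $\mathcal X$ as the set of $X$ which satisfy \eqref{eq:dioph} and the conclusion of Proposition~\ref{prop:nil4}, and whose projection to $\g/\z$ lies in the set given by the induction hypothesis for $M'$. It has full measure. Fix $X\in\mathcal X$. The flow is ergodic, by \eqref{eq:nilcorr} and ergodicity on $M'$.

Let $f$ be smooth, real and of zero mean. By \eqref{eq:CS} and \eqref{eq:nilcorr},
\[
\|S_Tf_\chi\|_2^2\leq CT\,|c_\chi(X)|^{-1}\|f_\chi\|_{C^2}^2\qquad(\chi\neq0).
\]
These bounds are summable by \eqref{eq:rapid} and \eqref{eq:dioph}. Together with orthogonality and the induction hypothesis for $f_0$, they give \eqref{eq:L2}. They also show that $\sigma^2(f)$ exists and equals $\sum_{\chi\in\Lambda}\sigma^2(f_\chi)$. We distinguish two cases.

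\smallskip
\noindent\textbf{Case A.} Suppose that $\sigma(f_\chi)>0$ for some $\chi\neq0$, so that $\sigma(f)>0$. Take the Heisenberg triple attached to $\chi$, and let $g:=Zf$. Then $g$ has zero mean and $g_\chi=2\pi icf_\chi$, so $\sigma(g_\chi)>0$. By \eqref{eq:holder} and Proposition~\ref{prop:nil4}, for all large $i$,
\[
\|S_{n_i}g\|_1\geq\|S_{n_i}g_\chi\|_1\geq\frac{\|S_{n_i}g_\chi\|_2^3}{\|S_{n_i}g_\chi\|_4^2}\geq C^{-1}\sqrt{n_i}.
\]
Both $f$ and $g$ satisfy \eqref{eq:L2}. By Lemma~\ref{lem:moment} and Proposition~\ref{prop:criterion} with $k=1$, the extension $\phi^f$ is ergodic.

\smallskip
\noindent\textbf{Case B.} Suppose that $\sigma(f_\chi)=0$ for all $\chi\neq0$, so that $\sigma(f)=\sigma(f_0)$. Lemma~\ref{lem:cohom} gives $f_\chi=Xv_\chi$ for each $\chi\neq0$. By \eqref{eq:rapid} and \eqref{eq:dioph}, the series $\sum_{\chi\neq0}v_\chi$ converges in $C^\infty(M)$. Its real part $v$ satisfies $f=f_0+Xv$.

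If $\sigma(f_0)=0$, then $f_0$ is a smooth coboundary by induction, and so is $f$. If $\sigma(f_0)>0$, the extension by $f_0$ is ergodic on $M'\times\R$ by induction, and on $M\times\R$ by Lemma~\ref{lem:lift}. The map $(x,r)\mapsto(x,r+v(x))$ conjugates it to $\phi^f$, which is therefore ergodic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rot}]
Apply Theorem~\ref{thm:nil} to the nilmanifold $M\times\R/\Z$. Its conclusion is unchanged when the generator is multiplied by a positive constant. By Fubini's theorem, it therefore holds for the generator $(X,1)$ for almost every $X\in\g$, that is, for almost every $a=\exp X\in G$.

Given $f$, choose $\psi\in C_c^\infty((0,1))$ with integral one, and define
\[
\widetilde f(x\exp(tX),t):=\psi(t)f(x),\qquad x\in M,\quad0\leq t<1.
\]
This is a smooth function of zero mean on $M\times\R/\Z$. The extension by $\widetilde f$ is the unit suspension of the map in the statement, so if it is ergodic then so is that map. Otherwise $\widetilde f$ has a smooth transfer function, and its restriction to $M\times\{0\}$ is the required $u$.
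\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uni}]
By Lemma~\ref{lem:unicorr} the flow is mixing. The same lemma and \eqref{eq:CS} show that, for every $h\in\Cb$ of zero mean, $\sigma(h)$ exists and $\|S_Th\|_2\leq C\sqrt T\,\|h\|_{C^r}$.

Suppose that $\sigma(f)=0$. By \eqref{eq:fejer},
\[
\|S_Tf\|_2^2=-\int_\R\min(T,|t|)\langle U_tf,f\rangle\,dt\leq C\int_\R|t|(1+|t|)^{-9/4}\,dt<\infty.
\]
So the functions $u_L:=-\frac1L\int_0^LS_Tf\,dT$ are bounded in $L^2(M)$. Since $U_tS_Tf=S_{T+t}f-S_tf$, we have $\|U_tu_L-u_L-S_tf\|_2\leq C|t|/L$. Any weak limit point of $u_L$ as $L\to\infty$ is thus a transfer function for $f$.

Suppose now that $\sigma(f)>0$, and let $g:=Z^9f$. Applying Lemma~\ref{lem:unicorr} nine times gives $\sigma(g)>0$. By \eqref{eq:holder} and Proposition~\ref{prop:uni4}, $\|S_ng\|_1\geq C^{-1}\sqrt n$ for all large $n$. By Lemma~\ref{lem:moment} and Proposition~\ref{prop:criterion} with $k=9$, the extension $\phi^f$ is ergodic.
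\end{proof}

\begin{remark}[Ergodicity is open and dense]\label{rk:generic}
In both theorems, the bound $\|S_Tf\|_2\leq C\sqrt T\|f\|_{C^r}$ shows that $\sigma$ is a continuous seminorm. Let us check that it is not identically zero, unless $M$ is a torus. Take one of the Heisenberg triples used above and a real $f$ of zero mean with $Zf\neq0$. Let $m_f$ be the joint spectral measure of $f$ for $(U_t,R_\theta)$, and let $\mathcal K_T(\xi):=\frac1T|\int_0^Te(t\xi)\,dt|^2$ be the Fej\'er kernel. By \eqref{eq:comm},
\[
\frac1T\|S_T(V_sf)\|_2^2=\int_{\R^2}\mathcal K_T(\xi+s\lambda)\,dm_f(\xi,\lambda).
\]
Integrate over $|s|\leq L$ and let $T\to\infty$. Bounded convergence on the left and Fatou's lemma on the right give
\[
\int_{-L}^L\sigma^2(V_sf)\,ds\geq\int_{|\xi|<L|\lambda|}\frac{dm_f(\xi,\lambda)}{|\lambda|},
\]
which is positive for large $L$. Hence the smooth functions of zero mean whose extension is not ergodic form a proper closed subspace.
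\end{remark}

\end{document}
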